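\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\Oav{\mathcal{O}_{\mathrm{av}}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[The optimal bound for energy-critical NLS]{The optimal spacetime bound for the four-dimensional energy-critical non-linear Schr\"odinger equation for radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

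\begin{abstract}
We show that spherically symmetric finite energy solutions of the defocusing energy-critical equation $iu_t+\Delta u=|u|^2u$ in $\R\times\R^4$ obey $\iint|u|^6\,dx\,dt\le CE(u)^{5/4}$, and that this growth rate is attained. The best previous bound was exponential in a power of the energy. It is due to Tao, who raised the question of a polynomial bound. The proof rests on a monotonicity formula with the same scaling as the energy, which comes from the complete integrability of the cubic equation on the line. The argument is specific to four dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$. The defocusing energy-critical non-linear Schr\"odinger equation on $\R^n$ is
\begin{equation}\label{nls}
iu_t+\Delta u=|u|^{\frac4{n-2}}u .
\end{equation}
Its conserved energy
$$E(u):=\int_{\R^n}\frac12|\nabla u|^2+\frac{n-2}{2n}|u|^{\frac{2n}{n-2}}\,dx$$
is unchanged by the symmetry $u\mapsto\lambda^{(n-2)/2}u(\lambda^2t,\lambda x)$. By a solution on a compact time interval we mean one in the class $C^0_t\dot H^1_x\cap L^{2(n+2)/(n-2)}_{t,x}$. The local theory of Cazenave and Weissler \cite{cw} reduces global existence and scattering for spherically symmetric data to the finiteness of
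$$M_n(E):=\sup\iint|u|^{\frac{2(n+2)}{n-2}}\,dx\,dt,$$
where $u$ ranges over all spherically symmetric solutions with $E(u)\le E$. The size of $M_n(E)$ measures how much non-linear interaction a given amount of energy can sustain, and it governs the constants in the stability and regularity theory.

Bourgain \cite{bourgain} proved that $M_n(E)$ is finite for $n=3,4$; see also Grillakis \cite{grillakis}. His induction on energy gives a tower of exponentials. Tao \cite{tao} removed the induction and showed in every dimension that
\begin{equation}\label{tao-bound}
M_n(E)\le C\exp(CE^C).
\end{equation}
The symmetry assumption was later removed by Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} for $n=3$, by Ryckman and Visan \cite{rv} for $n=4$, and by Visan \cite{visan} for $n\ge5$, with bounds that are much weaker than \eqref{tao-bound}. Dodson \cite{dodson} has obtained polynomial bounds for defocusing equations in terms of a critical Besov norm of the data, which is not a conserved quantity. For the focusing equation, Duyckaerts and Merle \cite{dm} studied the growth of the scattering norm near the ground state energy. To our knowledge \eqref{tao-bound} has not been improved in any dimension.

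In a footnote in \cite[\S3]{tao}, Tao raised the problem of replacing \eqref{tao-bound} by a polynomial bound, and explained the obstacle. The tools available at large energy are the Morawetz inequality and local conservation of mass. Both live at lower regularity than the energy, so they assign little weight to concentration at small scales. They allow the energy to concentrate again and again on a Cantor-like set of times, and such a pattern contains exponentially many bubbles.

In this paper we solve the problem in four dimensions, and find the exact order of growth.

\begin{theorem}\label{main}
Let $u$ be a spherically symmetric solution of $iu_t+\Delta u=|u|^2u$ on $[t_-,t_+]\times\R^4$. Then
\begin{equation}\label{main-bound}
\int_{t_-}^{t_+}\int_{\R^4}|u(t,x)|^6\,dx\,dt\le C\,E(u)^{5/4}
\end{equation}
for an absolute constant $C$. The exponent is optimal: there is an absolute constant $c>0$ such that
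$$cE^{5/4}\le M_4(E)\le CE^{5/4}\qquad\text{for all }E\ge1 .$$
\end{theorem}

By the usual subdivision of the time interval, the other Strichartz norms of $\nabla u$ are then also polynomially bounded in the energy. The exponent $5/4$ is the only one for which \eqref{main-bound} is invariant under the semiclassical scaling, and so we obtain an estimate that is uniform in Planck's constant.

\begin{corollary}\label{semiclassical}
Let $\hbar>0$, and let $u$ be a spherically symmetric finite energy solution of $i\hbar u_t+\hbar^2\Delta u=|u|^2u$ on $\R\times\R^4$. Then, with $C$ independent of $\hbar$,
$$\int_\R\int_{\R^4}|u|^6\,dx\,dt\le C\Bigl(\int_{\R^4}\frac{\hbar^2}2|\nabla u(0)|^2+\frac14|u(0)|^4\,dx\Bigr)^{5/4}.$$
\end{corollary}

This follows by applying Theorem \ref{main} to $\hbar^{-1}u(t/\hbar,x)$. It holds for all time and up to the spatial origin, so it remains valid after the limiting compressible Euler flow has formed shocks or imploded.

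We now sketch the proof. In the variable $y=\log|x|$, the function $q=2^{-1/2}|x|u$ solves
\begin{equation}\label{clock}
q_t=ie^{-2y}\bigl(q''-q-2|q|^2q\bigr).
\end{equation}
Without the factor $e^{-2y}$ this is the cubic equation on the line, which is completely integrable \cite{zs}. With the factor, the time derivative of a one-dimensional conserved quantity is no longer zero, but is the integral of a current against $e^{-2y}$. All of these quantities are invariant under translation in $y$, so they have the same scaling as the energy. For a suitable third order quantity $Q$ the current is positive, and one has the exact identity
\begin{equation}\label{virial-u}
2\pi^2\frac{dQ}{dt}=\int_{\R^4}|\Delta u|^2+|u|^6+\frac32\frac{|\nabla(|x|^2|u|^2)|^2}{|x|^4}\,dx .
\end{equation}
The middle term is the integrand of \eqref{main-bound}.

The energy does not control $Q$, and the right-hand side of \eqref{virial-u} is in general not integrable in time. So $Q$ must be cut off at some frequency $k$ in the variable $y$. An ordinary Fourier cutoff would spoil the cancellations that come from integrability. We use instead the transmission coefficient of the Zakharov--Shabat operator with potential $q$, at spectral parameter $k$. By the trace formulae, the resulting functional is bounded by $k$ times the energy.

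The exponent $5/4$ requires $k\sim E^{1/4}$. However $|q|$ can be as large as $E^{1/3}$ on thin shells, where the cutoff is not a perturbation of anything linear. We will show that the errors are nevertheless bounded pointwise, mainly by the sixth power of a maximal function of $q$. They are then of the same size as the quantity to be estimated, but they are essentially summable over dyadic $k$, whereas the main term recurs at each dyadic $k$. Superposing the functionals with $\Lambda\le k\le L\Lambda$, where $\Lambda\sim E^{1/4}$, therefore gains a factor $\log L$ on the part of the solution whose amplitude and frequency are at most $\Lambda$. Finally, a localized interaction Morawetz inequality in $y$ shows that this part controls the whole solution. A large absolute constant $L$ closes the estimate. No compactness or induction on energy is involved.

Several ingredients come from earlier work. Conserved quantities built by superposing transmission coefficients are due to Koch and Tataru \cite{kt} and Killip, Visan and Zhang \cite{kvz}. Harrop-Griffiths, Killip and Visan \cite{hkv} used the diagonal Green's function and its currents to prove local smoothing on the line, and our algebra in Section \ref{transmission-sec} is close to theirs. The one-dimensional interaction Morawetz identity is due to Planchon and Vega \cite{pv} and Colliander, Grillakis and Tzirakis \cite{cgt}. Bounded increasing functions of the dilation generator were used as multipliers by Soffer \cite{soffer}. The idea of seeking an energy-level estimate from a conserved quantity that is odd in the velocity was suggested by the work of Lions, Perthame and Tadmor \cite{lpt} on isentropic gas dynamics.

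Integrability is the reason for the restriction to $n=4$. We do not obtain a polynomial bound in other dimensions or without symmetry; see Remark \ref{other}.

\section{Notation and basic estimates}

From now on $n=4$. The constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, are absolute unless a dependence is shown. In particular they do not depend on the energy.

We use three standard facts from the local theory; see \cite{cw}, \cite{caz} and \cite[\S3]{rv}. First, solutions of sufficiently small energy satisfy $\iint|u|^6\lesssim E(u)^3$. Second, if $u$ is a solution on a compact interval, then data close to $u(t_-)$ in $\dot H^1$ give solutions on the same interval which are close to $u$ in $L^6_{t,x}$. Third, a solution with Schwartz data is a smooth function of time with values in Schwartz space. It therefore suffices to prove \eqref{main-bound} for spherically symmetric Schwartz solutions with $E(u)\ge c$. We fix such a solution $u$.

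\subsection{Logarithmic coordinates}

Regard $u$ as a function of $t$ and $r=|x|$. Write primes or $\partial$ for derivatives in $y\in\R$, and set
$$q(t,y):=2^{-1/2}e^yu(t,e^y),\qquad w:=e^{-2y},\qquad\rho:=|q|^2,\qquad j:=\Im(\bar qq').$$
Since $\zeta:=q''-q=2^{-1/2}e^{3y}\Delta u$, the equation takes the form \eqref{clock}, that is,
\begin{equation}\label{q-eq}
q_t=iwX,\qquad X:=\zeta-2\rho q .
\end{equation}
Integrals without a stated domain are over $y\in\R$. We have
$$\cE:=\int|q'|^2+\rho+\rho^2=\frac{E(u)}{2\pi^2},\qquad A(t):=\int w\rho^3=\frac1{16\pi^2}\int_{\R^4}|u|^6\,dx .$$
Our goal is the bound $\int A\,dt\lesssim\cE^{5/4}$.

As $y\to+\infty$, $q$ and its derivatives decay faster than any exponential. As $y\to-\infty$ they are $O(e^y)$, while $q'-q$, $\zeta$ and their derivatives are $O(e^{3y})$. Thus $q$ is a Schwartz function of $y$. We often use the rule $\int w\phi'=2\int w\phi$. It applies to expressions $\phi$ of degree at least four in $q$, and to $|\zeta|^2$, but not to $\rho$. We write $\|\cdot\|_p$ for the norm of $L^p(w\,dy)$.

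Let $Y:=e^{-y}\zeta$, and let $\hat Y$ be its Fourier transform in $y$, normalized to be unitary. For $k>0$ define
$$D(k):=\int_\R\frac{k^2}{k^2+\mu^2}|\hat Y(\mu)|^2\,d\mu .$$
This is a regularized version of $\int_{\R^4}|\Delta u|^2$. It increases with $k$, and $D(2k)\le4D(k)$. Since $Y=(\partial+2)(e^{-y}(q'-q))$, we have $\|q'-q\|_2^2\le D(k)/4$ for $k\ge2$. Also
$$\int w\rho^2=\int w\rho\rho'=2\int w\rho^2+2\int w\rho\Re(\bar q(q'-q)).$$
By Cauchy--Schwarz it follows that
\begin{equation}\label{quartic}
\int w\rho^2\le A^{1/2}D(k)^{1/2}\qquad(k\ge2).
\end{equation}

\subsection{Maximal functions and smoothing}

Define
$$\cM\phi(y):=|\phi(y)|+\sup_{\ell\ge4}\ \ell\int_\R e^{-\ell|z|}|\phi(y+z)|\,dz .$$
This is dominated by $|\phi|$, the Hardy--Littlewood maximal function over scales at most $1$, and $e^{-4|\cdot|}*|\phi|$. Hence $\cM$ is bounded on $L^p(w\,dy)$ for $2\le p<\infty$.

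Given $k\ge4$, put $\eps:=1/k$ and
$$S^\pm\phi(y)=S_k^\pm\phi(y):=(1\mp\eps\partial)^{-1}\phi(y)=k\int_0^\infty e^{-kz}\phi(y\pm z)\,dz .$$
Then $|S^\pm\phi|\le\cM\phi$, and
\begin{equation}\label{resolvent}
S^+S^-=\tfrac12(S^++S^-),\qquad\eps\partial S^+S^-=\tfrac12(S^+-S^-).
\end{equation}
Our pointwise estimates will be stated in terms of the functions
$$a:=\cM\cM q,\qquad b_k:=\cM\cM S_k^+\zeta .$$
Note that $a>0$ everywhere. Since $e^{-y}S_k^+\zeta=k(k-1-\partial)^{-1}Y$, we have
\begin{equation}\label{ab}
\|a\|_6^6\lesssim A,\qquad\|a\|_4^4\lesssim\int w\rho^2,\qquad\|b_k\|_2^2\lesssim D(k).
\end{equation}
For $k\ge\kappa\ge4$ we also set
\begin{equation}\label{theta-def}
\theta=\theta_{k,\kappa}(y):=\frac1k+\min\Bigl(1,\frac{b_\kappa}{k\kappa a}\Bigr)^{1/2}.
\end{equation}
One should think of $a$ as the local amplitude of $q$, and of $\theta$ as its local frequency divided by $k$.

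\begin{lemma}\label{smoothing}
Let $k\ge\kappa\ge4$ and $v:=S_k^+S_k^-q$, so that $q=v-\eps^2v''$. Then
\begin{equation}\label{v-bounds}
\cM v\le a,\qquad\eps|v'|\lesssim a\theta,\qquad\eps^2\cM(v'')\lesssim a\theta^2 .
\end{equation}
Furthermore
\begin{equation}\label{q-prime}
|q'|\lesssim a+(ab_k)^{1/2}+b_k/k .
\end{equation}
\end{lemma}

\begin{proof}
We have $|v|\le\cM q$ and $\eps^2|v''|=|v-q|\le2\cM q$, so $\cM v\le a$ and $\eps^2\cM(v'')\le2a$. Next,
$$v''-v=S_k^+S_k^-\zeta=S_k^+S_k^-(1-\partial/\kappa)S_\kappa^+\zeta .$$
By \eqref{resolvent} this is $O(\frac k\kappa\cM S_\kappa^+\zeta)$. Thus $\eps^2\cM(v'')\lesssim\eps^2a+b_\kappa/(k\kappa)$, and the last bound in \eqref{v-bounds} follows.

For $\ell\ge4$, the identity $v'=\partial(\ell^2-\partial^2)^{-1}(\ell^2v-v'')$ gives $|v'|\le\ell\cM v+\ell^{-1}\cM(v'')$. At a given point we choose $\ell=4k\theta$ and obtain the middle bound.

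Finally take $\kappa=k$, so that $|v'|\lesssim a+(ab_k)^{1/2}$. Since $q'=(1-\eps^2)v'-\eps^2(v''-v)'$ and $\eps(v''-v)'=(1-S_k^-)S_k^+\zeta$, we obtain \eqref{q-prime}.
\end{proof}

\subsection{A virial identity with the scaling of the energy}

The following is \eqref{virial-u} in logarithmic coordinates. It is the model for everything below, although we will only use a regularized version.

\begin{proposition}\label{virial}
The quantity $Q:=\int\Im(\bar q'q'')+(3\rho+1)j$ satisfies
$$\frac{dQ}{dt}=\int w\bigl(2|\zeta|^2+6(\rho')^2+8\rho^3\bigr).$$
\end{proposition}

\begin{proof}
The first variation of $Q$ in the direction $\phi$ is $2\Re\int\bar\phi\,i(\zeta'-6\rho q')$. So by \eqref{q-eq}, $dQ/dt=2\int w\Re(\bar X(\zeta'-6\rho q'))$. Using $\rho'''=2\Re(\bar qq''')+3(|q'|^2)'$ one finds
$$\Re\bigl(\bar X(\zeta'-6\rho q')\bigr)=\Bigl(\tfrac12|\zeta|^2-\rho\rho''+\tfrac12(\rho')^2+2\rho^2+2\rho^3\Bigr)' .$$
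Now integrate by parts, and use
\begin{equation}\label{rho-ibp}
-\int w\rho\rho''=\int w\bigl((\rho')^2-2\rho^2\bigr).\qedhere
\end{equation}
\end{proof}

\subsection{The transmission coefficient}\label{transmission-sec}

For $k\in\C$ with $\Re k>0$, let $f$ and $h$ solve the Riccati equations
\begin{equation}\label{riccati}
f'=kf-q+\bar qf^2,\quad f(+\infty)=0;\qquad h'=-kh+\bar q-qh^2,\quad h(-\infty)=0 .
\end{equation}
Explicitly $f=\psi_1/\psi_2$, where $(\psi_1,\psi_2)$ is the Jost solution of $\psi_1'=k\psi_1-q\psi_2$, $\psi_2'=-\bar q\psi_1$ that tends to $(0,1)$ at $+\infty$. It is given by a convergent Volterra series, and is holomorphic in $k$ and smooth in $t$. We have
\begin{equation}\label{disc}
(1-|f|^2)'=-2(\Re k)|f|^2+2(1-|f|^2)\Re(\bar qf).
\end{equation}
The right-hand side is negative when $|f|=1$, so $|f|$ cannot reach $1$ as $y$ decreases. Thus $f$ is globally defined and $|f|<1$. From
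$$f(y)=\int_0^\infty e^{-kz}(q-\bar qf^2)(y+z)\,dz$$
we see that $f\to0$ at $-\infty$ as well. The same statements hold for $h$, by reflection.

Define $\Phi(k):=\int\bar qf=\log\psi_2(-\infty)$. This is the logarithm of the reciprocal of the transmission coefficient. The next lemma is a form of the classical trace formulae \cite{zs}, \cite{ft}.

\begin{lemma}\label{trace}
At each time there is a non-negative measure $\nu$ on $\R$ such that
$$\Phi(k)=\int_\R\frac{d\nu(\mu)}{k-i\mu},\qquad\int_\R\mu\,d\nu=\int j,\qquad\int_\R(1+\mu^2)\,d\nu=\cE .$$
\end{lemma}

\begin{proof}
Dividing \eqref{disc} by $1-|f|^2$ and integrating gives
$$\Re\Phi=(\Re k)\int\frac{|f|^2}{1-|f|^2}\ge0 .$$
Iterating the integral equation for $f$ gives, as $k\to+\infty$,
$$\Phi(k)=\frac1k\int\rho+\frac i{k^2}\int j-\frac1{k^3}\int(|q'|^2+\rho^2)+O_q(k^{-4}).$$
By the Herglotz theorem, a holomorphic function on the right half-plane with non-negative real part, and of size $O(1/k)$ on the positive axis, has the stated form with $\nu$ finite. Here $\nu(\R)=\lim k\Phi(k)=\int\rho$. Monotone convergence in
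$$k^2\bigl(\nu(\R)-k\Re\Phi(k)\bigr)=\int_\R\frac{k^2\mu^2}{k^2+\mu^2}\,d\nu$$
gives $\int\mu^2\,d\nu=\int|q'|^2+\rho^2$. Dominated convergence in $k^2\Im\Phi(k)$ then gives the first moment.
\end{proof}

From now on $k\ge4$ is real. We define
\begin{equation}\label{Qk}
Q_k:=\int j-(k^2-1)\Im\Phi(k)=\int_\R(1+\mu^2)\frac\mu{k^2+\mu^2}\,d\nu(\mu).
\end{equation}
Formally $k^2Q_k\to Q$ as $k\to\infty$. Since $\int_0^\infty\frac{|\mu|}{k^2+\mu^2}\,dk\le\frac\pi2$, we have
\begin{equation}\label{Qk-bound}
\int_4^\infty|Q_k|\,dk\le\frac\pi2\cE .
\end{equation}

To differentiate $Q_k$ in time we introduce the entries of the diagonal Green's function,
$$g_+:=\frac{2f}{1+fh},\qquad g_-:=\frac{2h}{1+fh},\qquad\gamma:=\frac{-2fh}{1+fh},$$
and the combination $P:=qg_-+\bar qg_+$. From \eqref{riccati} we get $(fh)'=(\bar qf-qh)(1+fh)$, and hence
\begin{equation}\label{green}
g_+'=kg_+-2q(1+\gamma),\qquad g_-'=-kg_-+2\bar q(1+\gamma),\qquad\gamma'=qg_--\bar qg_+ .
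\end{equation}
The parts of $f$ and $h$ that are linear in $q$ are $f_1:=\eps S^+q$ and $h_1:=\eps S^-\bar q$. The quadratic parts of $\gamma$ and $P$ are $\gamma_2:=-2f_1h_1$ and $P_2:=2(qh_1+\bar qf_1)$.

\begin{proposition}\label{flux}
For $k\ge4$ we have
$$\frac{dQ_k}{dt}=\frac{D(k-1)}{k-1}-\frac{D(k+1)}{k+1}+N_k,$$
where
$$N_k:=\int w\bigl(2\rho^2-(k^2-1)\Re\cN\bigr),\qquad\cN:=(k^2+3)(\gamma-\gamma_2)+2k(P-P_2)-6\rho\gamma .$$
\end{proposition}

\begin{proof}
We have $f_t'=(k+2\bar qf)f_t-q_t+\bar q_tf^2$. The second equation in \eqref{green} can be written as $g_-'=-(k+2\bar qf)g_-+2\bar q$. Hence
$$(g_-f_t)'=2\bar qf_t-g_-(q_t-\bar q_tf^2).$$
Integrating this, and using $2f-f^2g_-=g_+$, we obtain
$$\Phi_t=\frac12\int q_tg_-+\bar q_tg_+=\frac i2\int w(Xg_--\bar Xg_+).$$
Put $R:=q'g_--\bar q'g_+$. From \eqref{green} we compute
\begin{align*}
\gamma''&=R-kP+4\rho(1+\gamma),\\
P'&=q'g_-+\bar q'g_+-k\gamma',\\
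R'&=q''g_--\bar q''g_+-k(P'+k\gamma')+2\rho'(1+\gamma).
\end{align*}
Together these give
\begin{equation}\label{current}
Xg_--\bar Xg_+=\bigl(\gamma''+2kP+(k^2-1)\gamma-6\rho(1+\gamma)\bigr)' .
\end{equation}
This identity holds for every Schwartz potential, so it also holds for the quadratic parts of the two sides. We subtract those parts. As $y\to-\infty$, the functions $f,h$ are $O(e^y)$ and $f-f_1$, $h-h_1$ are $O(e^{3y})$, together with their derivatives. What remains of the bracket in \eqref{current} is therefore $O(e^{4y})$, and we may integrate by parts to get
$$\Phi_t=i\int w(\zeta h_1-\bar\zeta f_1)+i\int w\cN .$$
The first term is the variation of the quadratic form $\int\bar qf_1$ in the direction $iw\zeta$. Similarly
$$\frac d{dt}\int j=-2\int w\Re(\bar Xq')=-2\int w\Re(\bar\zeta q')+2\int w\rho^2,$$
and the first term is the variation of $\int j$ in the direction $iw\zeta$.

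Thus $dQ_k/dt-N_k$ is the variation in the direction $iw\zeta$ of the quadratic form
$$\int_\R(1+\mu^2)\varphi(\mu)|\hat q(\mu)|^2\,d\mu,\qquad\varphi(\mu):=\frac\mu{k^2+\mu^2}=\frac12\Bigl(\frac1{\mu+ik}+\frac1{\mu-ik}\Bigr).$$
Since $(1-\partial^2)q=-\zeta$ and $\zeta=e^yY$, this variation equals
$$-2\Im\int w\bar\zeta\,\varphi(-i\partial)\zeta=-2\int_\R\Im\varphi(\mu-i)\,|\hat Y(\mu)|^2\,d\mu .$$
The claim follows because
$$-2\Im\varphi(\mu-i)=\frac{k-1}{(k-1)^2+\mu^2}-\frac{k+1}{(k+1)^2+\mu^2}.\qedhere$$
\end{proof}

\subsection{An interaction Morawetz inequality}

For $\Lambda>0$ let
$$A_\Lambda(t):=\int_{\{a\le\Lambda\}}w\rho^3 .$$
The next estimate says that, up to a time derivative, $A$ is controlled by amplitudes and frequencies of size $O(\cE^{1/4})$.

\begin{proposition}\label{interaction}
There are absolute constants $C_0\ge400$ and $C_1$, and a function $I(t)$ with $|I|\lesssim\cE^{5/4}$, such that for $\Lambda:=C_0(1+\cE^{1/4})$ we have
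$$\frac{dI}{dt}\ge\frac12A-C_1\bigl(A_\Lambda+D(\Lambda)\bigr).$$
\end{proposition}

\begin{proof}
Let $\chi$ be $\frac12\operatorname{sgn}$ times an even bump function which is supported in $[-1,1]$ and equals $1$ near the origin. Then $\chi'=\delta_0-\psi$, with $\psi$ smooth and supported in $[-1,1]$. Set
$$\rho^\sharp(y):=\int_{-1}^1\rho(y+z)\,dz,\qquad V:=\chi*\rho,\qquad I:=\int Vj .$$
Thus $V'=\rho-\psi*\rho$. The functions $V$, $\psi*\rho$ and the derivatives of $\psi*\rho$ are $O(\rho^\sharp)$. By Young's inequality, the $L^4(dy)$ and $L^\infty$ norms of $\rho^\sharp$ are $O(\cE^{1/2})$. Hence
$$|I|\lesssim\|\rho^\sharp\|_{L^4(dy)}\|q\|_{L^4(dy)}\|q'\|_{L^2(dy)}\lesssim\cE^{5/4}.$$

From \eqref{q-eq} we have $\rho_t=-2wj'$ and
$$j_t=-w\bigl(|q'|^2-\rho-\rho^2\bigr)'+\Bigl(w\bigl(\tfrac12\rho''-|q'|^2-\rho-2\rho^2\bigr)\Bigr)' .$$
The first equation gives $V_t=-2wj+(2\psi-4\chi)*(wj)$. Since
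$$2|j(y)||j(z)|\le\rho(y)|q'(z)|^2+\rho(z)|q'(y)|^2,$$
it follows that $\int V_tj=-2\int wj^2+O(\int w\rho^\sharp|q'|^2)$. The second equation gives
\begin{align*}
\int Vj_t&=\int wV'\bigl(2|q'|^2+\rho^2-\tfrac12\rho''\bigr)-2\int wV\bigl(|q'|^2-\rho-\rho^2\bigr)\\
&=\int w\rho\bigl(2|q'|^2+\rho^2-\tfrac12\rho''\bigr)+O\Bigl(\int w\rho^\sharp(|q'|^2+\rho+\rho^2)\Bigr),
\end{align*}
where the term $w(\psi*\rho)\rho''$ was integrated by parts twice. Using $2\rho|q'|^2-2j^2=\frac12(\rho')^2$ and \eqref{rho-ibp}, we arrive at
\begin{equation}\label{I-dot}
\frac{dI}{dt}=\int w\bigl(\rho^3+(\rho')^2-\rho^2\bigr)+O\Bigl(\int w\rho^\sharp(|q'|^2+\rho+\rho^2)\Bigr).
\end{equation}

We now estimate the unfavourable terms. Write $b=b_\Lambda$ and $D=D(\Lambda)$, and note that $\|\rho^\sharp\|_p\lesssim\|\rho\|_p$. By \eqref{q-prime}, H\"older's inequality, \eqref{ab} and \eqref{quartic},
\begin{align*}
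\int w\rho^2+\int w\rho^\sharp(|q'|^2+\rho)&\lesssim\int w\rho^2+\int w\rho^\sharp\bigl(a^2+ab+\Lambda^{-2}b^2\bigr)\\
&\lesssim A^{1/2}D^{1/2}+D .
\end{align*}
Splitting into the regions $a\le\Lambda$ and $a>\Lambda$, we also have
$$\int w\rho^\sharp\rho^2\lesssim\|\rho^\sharp\|_3A_\Lambda^{2/3}+\cE^{1/2}\Lambda^{-2}\int wa^6\lesssim A^{1/3}A_\Lambda^{2/3}+C_0^{-2}A .$$
Insert these bounds in \eqref{I-dot}, take $C_0$ large, and use Young's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}

We need a lower bound for the term $N_k$ of Proposition \ref{flux}. Proposition \ref{virial} suggests that $N_k\approx k^{-2}\int w(6(\rho')^2+8\rho^3)$ when the amplitude and the frequency of $q$ are small compared with $k$. The following lemma gives a bound of this kind with no assumption on $q$. Its proof is a computation, which we postpone to Section \ref{appendix}.

\begin{lemma}\label{technical}
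Let $k\ge\kappa\ge400$, and let $\theta=\theta_{k,\kappa}$ be as in \eqref{theta-def}. Then
$$N_k\ge\frac8{k^2}A_k-C\int wa^4\Bigl(\theta^3+\min\bigl(1,a^3/k^3\bigr)\Bigr).$$
\end{lemma}

We now superpose the functionals $Q_k$. Let $\Lambda\ge400$ and $L\ge4$, and put $K:=L\Lambda$. Define the non-decreasing weight $m$ by
$$m(k):=0\quad(k\le\Lambda),\qquad m(k):=\min(k,K)-\Lambda\quad(k\ge\Lambda),$$
and set
$$\cQ(t):=\int_\Lambda^\infty m(k)Q_k(t)\,dk .$$
By \eqref{Qk-bound},
\begin{equation}\label{cQ-bound}
|\cQ(t)|\le\frac\pi2L\Lambda\,\cE .
\end{equation}

\begin{proposition}\label{gain}
There is an absolute constant $C_2$, independent of $\Lambda$ and $L$, such that
$$\cQ(t_+)-\cQ(t_-)\ge\int_{t_-}^{t_+}\Bigl(\frac{\log L}2\bigl(A_\Lambda+D(\Lambda)\bigr)-C_2A\Bigr)\,dt .$$
\end{proposition}

\begin{proof}
We integrate the identity of Proposition \ref{flux} in time, and then against $m(k)\,dk$. We apply Lemma \ref{technical} with $\kappa:=\min(k,K)$. To be precise, we integrate over a bounded range of $k$ and then pass to the limit. This is justified by \eqref{Qk-bound}, by the bound $O(k^{-2}\|\zeta\|_2^2)$ for the difference of the two $D$ terms in Proposition \ref{flux}, and by the estimates below. We work at a fixed time, and write
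$$\cD:=\int_\Lambda^KD(k)\frac{dk}k .$$
By the properties of $D$, we have $\cD\ge D(\Lambda)\log L$ and $\cD\gtrsim D(K)$.

Consider first the linear terms. Since $m$ is bounded and $D(k)/k\to0$, a change of variables gives
\begin{align*}
\int_\Lambda^\infty m(k)\Bigl(\frac{D(k-1)}{k-1}-\frac{D(k+1)}{k+1}\Bigr)dk&=\int_0^\infty\bigl(m(k+1)-m(k-1)\bigr)D(k)\frac{dk}k\\
&\ge\cD .
\end{align*}
The main term of Lemma \ref{technical} contributes at least
$$8A_\Lambda\int_\Lambda^K\frac{k-\Lambda}{k^2}\,dk=8\Bigl(\log L-1+\frac1L\Bigr)A_\Lambda\ge A_\Lambda\log L .$$

For the error terms we perform the $k$ integral first, at a fixed point $y$, using $m(k)\le\min(k,K)$. Let $0<\delta<1$. The amplitude term, and the term $1/k$ in \eqref{theta-def}, contribute
$$\int_\Lambda^\infty ka^4\bigl(\min(1,a^3/k^3)+k^{-3}\bigr)\,dk\lesssim a^6+a^4 .$$
For the rest of $\theta^3$, in the range $\Lambda\le k\le K$, Young's inequality gives
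\begin{align*}
k^2a^4\min\Bigl(1,\frac{b_k}{k^2a}\Bigr)^{3/2}&=\min\bigl(k^2a^4,\,k^{-1}a^{5/2}b_k^{3/2}\bigr)\\
&\le\delta b_k^2+C_\delta\min\bigl(k^2a^4,\,k^{-4}a^{10}\bigr).
\end{align*}
The integral of the last minimum against $dk/k$ over $(0,\infty)$ is $\frac34a^6$. The range $k\ge K$ contributes at most
$$Ka^4\int_0^\infty\min\Bigl(1,\frac{b_K}{kKa}\Bigr)^{3/2}dk=3a^3b_K\le\delta b_K^2+C_\delta a^6 .$$
Now integrate against $w\,dy$. By \eqref{ab} and \eqref{quartic}, the total error is at most
$$C\delta\cD+C_\delta A+CA^{1/2}D(\Lambda)^{1/2}.$$
Since $D(\Lambda)\le\cD$, a small absolute choice of $\delta$ makes this at most $\frac12\cD+C_2A$. The claim follows.
\end{proof}

We can now prove \eqref{main-bound}. Take $\Lambda=C_0(1+\cE^{1/4})$ as in Proposition \ref{interaction}. Let $C_3:=2(C_2+1)$, and choose the absolute constant $L\ge4$ so that $\frac12\log L\ge C_1C_3$. Adding $C_3$ times the time integral of Proposition \ref{interaction} to Proposition \ref{gain}, we obtain
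$$\int_{t_-}^{t_+}A\,dt\le\bigl[\cQ+C_3I\bigr]_{t_-}^{t_+}.$$
By \eqref{cQ-bound} and the bound on $I$, the right-hand side is $O(\cE+\cE^{5/4})$. As we have reduced to the case $\cE\gtrsim1$, this proves \eqref{main-bound}. In particular spherically symmetric solutions are global.

It remains to prove the lower bound. Let $E\ge1$, let $\phi\ne0$ be a fixed real radial bump function on $\R^4$, and take $u(0)=c_0E^{1/4}\phi$. For a small absolute constant $c_0$ we have $E(u)\le E$. Local conservation of mass, as in \cite[\S2]{tao}, gives
$$\Bigl|\frac d{dt}\int_{\R^4}\phi^2|u|^2\,dx\Bigr|=4\Bigl|\int_{\R^4}\phi\nabla\phi\cdot\Im(\bar u\nabla u)\,dx\Bigr|\lesssim E^{1/2}\|\phi u\|_{L^2(\R^4)} .$$
Since $\|\phi u(0)\|_{L^2}\sim E^{1/4}$, it follows that $\|\phi u(t)\|_{L^2}\gtrsim E^{1/4}$ for $|t|\le cE^{-1/4}$. By H\"older's inequality, $\int_{\R^4}|u(t)|^6\,dx\gtrsim E^{3/2}$ for these times. Hence $M_4(E)\gtrsim E^{5/4}$, and Theorem \ref{main} is proved.

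\begin{remark}\label{other}
In any dimension, the data $c_0E^{(n-2)/2n}\phi$ show in the same way that $M_n(E)\ge c_nE^{(n+1)/n}$ for $E\ge1$. Theorem \ref{main} says that for $n=4$ no sequence of repeated concentrations can do more than a constant factor better than this single bump. The logarithmic change of variables is also available in any dimension, but it leads to the one-dimensional equation with non-linearity $|q|^{4/(n-2)}q$. Only for $n=4$ do we have the conservation laws behind Propositions \ref{virial} and \ref{flux}. We do not know whether $M_n(E)$ grows polynomially when $n\ne4$, or whether \eqref{main-bound} holds without symmetry.
\end{remark}

\section{Appendix: Proof of Lemma \ref{technical}}\label{appendix}

Fix $k\ge\kappa\ge400$, and write $\eps=1/k$ and $\sigma:=a/k$. Recall that $\eps\le\theta\lesssim1$. Put $F:=kf$ and $H:=kh$, so that
\begin{gather}
F=S^+(q-\eps^2\bar qF^2),\qquad H=S^-(\bar q-\eps^2qH^2),\label{FH}\\
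\gamma=\frac{-2\eps^2FH}{1+\eps^2FH},\qquad kP=\frac{2(qH+\bar qF)}{1+\eps^2FH}.\label{gP}
\end{gather}
With $v$ as in Lemma \ref{smoothing}, define
$$p:=S^+q=v+\eps v',\quad\tilde p:=S^-\bar q=\bar v-\eps\bar v',\quad Z:=S^+(\bar qp^2),\quad\tilde Z:=S^-(q\tilde p^2).$$
Then $\gamma_2=-2\eps^2p\tilde p$ and $kP_2=2(q\tilde p+\bar qp)$. The cubic parts of $F$ and $H$ are $-\eps^2Z$ and $-\eps^2\tilde Z$. So the quartic part $\cN_4$ of $\cN$ is given by
\begin{equation}\label{N4}
\begin{split}
k^2\cN_4={}&2(1+3\eps^2)\bigl(p\tilde Z+\tilde pZ+p^2\tilde p^2\bigr)\\
&-4\bigl(q\tilde Z+\bar qZ+(q\tilde p+\bar qp)p\tilde p\bigr)+12\rho p\tilde p .
\end{split}
\end{equation}
Let $T:=2\rho^2-(k^2-1)\cN_4$. Then
$$N_k=\int w\Re T-(k^2-1)\int w\Re(\cN-\cN_4),$$
and Lemma \ref{technical} follows from the three estimates
\begin{align}
\int w\Re T&=6\eps^2\int w\bigl((|v|^2)'\bigr)^2+O\Bigl(\int wa^4\theta^3\Bigr),\label{claim1}\\
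(k^2-1)(\cN-\cN_4)&=-8\eps^2\rho^3+O\bigl(a^4(\theta^3+\sigma^3)\bigr)\qquad\text{where }\sigma\le1,\label{claim2}\\
(k^2-1)(\cN-\cN_4)&=O(a^4)\qquad\text{where }\sigma>1.\label{claim3}
\end{align}

\subsection{Local bounds}

Fix a point $y_0$. In pointwise statements, $a$, $\theta$ and $\sigma$ are evaluated at $y_0$, and all constants are independent of $y_0$. We write $\phi=\cO(\lambda)$ if
$$|\phi(y_0+z)|\lesssim\lambda e^{sk|z|/100}\quad\text{for all }z,$$
and $\phi=\Oav(\lambda)$ if
$$k\int_\R e^{-sk|z|/100}|\phi(y_0+z)|\,dz\lesssim\lambda .$$
Here $s$ is an integer, which in each use below is at most $30$. We have three rules.
\begin{enumerate}
\item The product of $\cO(\lambda)$ with $\cO(\lambda')$ is $\cO(\lambda\lambda')$, and its product with $\Oav(\lambda')$ is $\Oav(\lambda\lambda')$. The values of $s$ add.
\item A function which is $\cO(\lambda)$ is $\Oav(\lambda)$, with $s$ increased by one.
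\item If $\phi=\Oav(\lambda)$ then $S^\pm\phi=\cO(\lambda)$, with the same $s$.
\end{enumerate}
The last rule holds because $e^{-k|z-z'|}\le e^{sk|z|/100}e^{-sk|z'|/100}$.

Since $k/100\ge4$, any function $\phi$ is $\Oav(\cM\phi(y_0))$ with $s=1$. Let $v_0:=v(y_0)$, so that $|v_0|\le a$. By \eqref{v-bounds}, and two applications of the fundamental theorem of calculus,
\begin{equation}\label{local}
\eps^2v''=\Oav(a\theta^2),\qquad\eps v'=\cO(a\theta),\qquad v=v_0+\cO(a\theta).
\end{equation}
Also $\eps^2|v''(y_0)|\lesssim a\theta^2$. It follows that
\begin{equation}\label{local2}
q=v_0+\Oav(a\theta),\qquad p=v_0+\cO(a\theta),\qquad Z=|v_0|^2v_0+\cO(a^3\theta),
\end{equation}
and that $q(y_0)=v_0+O(a\theta)$. The same holds for $\tilde p$ and $\tilde Z$, with $\bar v_0$ in place of $v_0$.

We also need a bound for the denominator in \eqref{gP} which is valid at large amplitude. By \eqref{disc}, the positive function $\eta:=1-|f|^2$ satisfies $\eta'\le-2k+2(k+|q|)\eta$. Hence
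$$\eta(y_0)\ge2k\int_0^{1/(k+a)}\exp\Bigl(-2\int_0^z\bigl(k+|q(y_0+z')|\bigr)\,dz'\Bigr)dz .$$
The inner integral is at most $1+e$, as one sees by taking $\ell=k+a$ in the definition of $\cM q$. Since $|1+fh|\ge1-|f|\ge\eta/2$, we conclude that
\begin{equation}\label{denominator}
|1+fh|\gtrsim(1+\sigma)^{-1}.
\end{equation}

\subsection{The quartic terms}

We prove \eqref{claim1}. We first show that $T$ may be replaced by its formal expansion to second order in $\eps$, and then compute that expansion.

Substitute $q=v-\eps^2v''$, $p=v+\eps v'$ and $\tilde p=\bar v-\eps\bar v'$. Call the power of $\eps$ in a monomial its \emph{order}. By \eqref{local}, a monomial of degree $d$ in $v$ and of order $r$ is $O(a^d\theta^r)$ at $y_0$. It is also $\Oav(a^d\theta^r)$ if it contains at most one second derivative.

Write $\bar qp^2=B_0+B_1+B_2+B_3$, where $B_r$ has order $r$ for $r\le2$ and $B_3$ collects the higher orders. Each monomial contains at most one second derivative, and those in $B_0$ and $B_1$ contain none. Put
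$$Z_0:=B_0,\qquad Z_1:=B_1+\eps Z_0',\qquad Z_2:=B_2+\eps Z_1' .$$
Two applications of $S^+=1+\eps S^+\partial$ give
$$Z=Z_0+Z_1+Z_2+(S^+Z_2-Z_2)+S^+B_3 .$$
At $y_0$, the last term is $O(a^3\theta^3)$, while $Z_2$ and $S^+Z_2$ are $O(a^3\theta^2)$. By \eqref{N4}, the coefficient of $Z$ in $T$ is $2\bar v+O(a\theta)$. Moreover $S^+Z_2-Z_2=\eps(S^+Z_2)'$, so
$$\int w\bar v\,(S^+Z_2-Z_2)=\eps\int w(2\bar v-\bar v')\,S^+Z_2=O\Bigl(\int wa^4\theta^3\Bigr).$$
Thus in $\int wT$ we may replace $Z$ by $Z_0+Z_1+Z_2$, with an acceptable error. We treat $\tilde Z$ in the same way, and then discard all monomials of order at least three. What is left is the formal expansion of $T$ to order $\eps^2$, written in terms of $v$.

It is easier to compute this expansion first in terms of $q$. Formally,
\begin{align*}
p&=q+\eps q'+\eps^2q''+\cdots,\\
Z&=\rho q+\eps\bigl(4\rho q'+q^2\bar q'\bigr)+\eps^2\bigl(6\rho q''+q^2\bar q''+6q|q'|^2+5\bar q(q')^2\bigr)+\cdots .
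\end{align*}
The series for $\tilde p$ and $\tilde Z$ are obtained by conjugating and changing the sign of $\eps$. The series for $T$ is unchanged by this operation, so its real part is even in $\eps$. Its constant term is $2\rho^2-(6-16+12)\rho^2=0$. Set
$$\alpha:=\rho\Re(\bar qq''),\qquad\beta:=\rho|q'|^2,\qquad\tau:=\Re\bigl(\bar q^2(q')^2\bigr).$$
The real parts of the coefficients of $\eps^2$ in the products in \eqref{N4} are as follows.
$$\begin{array}{c|c}
p\tilde Z,\ \tilde pZ&8\alpha+2\beta+4\tau\\
p^2\tilde p^2&4\alpha-4\beta+2\tau\\
q\tilde Z,\ \bar qZ&7\alpha+6\beta+5\tau\\
(q\tilde p+\bar qp)p\tilde p&6\alpha-4\beta+2\tau\\
\rho p\tilde p&2\alpha-\beta
\end{array}$$
So the coefficient of $\eps^2$ in $\Re k^2\cN_4$ is $18\rho^2-16\alpha-44\beta-28\tau$. Since $T=2\rho^2-(1-\eps^2)k^2\cN_4$, the coefficient of $\eps^2$ in $\Re T$ is
$$16(\alpha+2\beta+\tau-\rho^2)+12(\beta+\tau)=4\bigl((\rho^2)''-4\rho^2\bigr)+6(\rho')^2 .$$
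As $\Re T$ has no terms of lower order, the substitution $q=v-\eps^2v''$ simply replaces $\rho$ by $|v|^2$ in this expression. The first term on the right then integrates to zero against $w$. This proves \eqref{claim1}.

\subsection{The higher order terms}

Suppose first that $\sigma\le1$ at $y_0$. Since $|f|<1$, equation \eqref{FH} gives $|F|\le2S^+|q|$, so $F=\cO(a)$. Let $W:=S^+(\bar qF^2)$, so that $F=p-\eps^2W$. From \eqref{local2} and the three rules we get, in turn,
$$W=\cO(a^3),\qquad F=v_0+\cO\bigl(a(\theta+\sigma^2)\bigr),\qquad W=|v_0|^2v_0+\cO\bigl(a^3(\theta+\sigma^2)\bigr).$$
Since $Z-W=\eps^2S^+(\bar q(p+F)W)$, it follows that at $y_0$
$$F=p-\eps^2Z+2\eps^4|v_0|^4v_0+O\bigl(a\sigma^4(\theta+\sigma^2)\bigr).$$
The same expansion holds for $H$, with $\tilde p,\tilde Z,\bar v_0$ in place of $p,Z,v_0$. By \eqref{denominator},
$$(1+\eps^2FH)^{-1}=1-\eps^2FH+\eps^4F^2H^2+O(\sigma^6).$$
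We insert these expansions in \eqref{gP} and in the definition of $\cN$. The terms of degree two cancel, and those of degree four make up $\cN_4$. The remaining terms are of degree six, up to an error $O(a^2\sigma^4(\theta+\sigma^2))$. By \eqref{local2}, we may evaluate them as if $q$ were the constant $v_0$, with an error of the same size.

For that constant potential, writing $\xi:=\eps^2|v_0|^2$, we have $F=\bar H=v_0(1-\xi+2\xi^2+\cdots)$, and so
$$\gamma=-2\xi+6\xi^2-20\xi^3+\cdots,\qquad kP=4|v_0|^2(1-2\xi+6\xi^2+\cdots).$$
Thus the terms $k^2\gamma$, $2kP$ and $-6\rho\gamma$ contribute $-20$, $48$ and $-36$ times $\eps^4|v_0|^6$. The term $3\gamma$ contributes $O(\eps^2a^2\sigma^4)$, which is acceptable because $\eps\le\theta$. Therefore
$$\cN-\cN_4=-8\eps^4|v_0|^6+O\bigl(a^2\sigma^4(\theta+\sigma^2)\bigr).$$
Multiply by $k^2-1$, and use $|v_0|^6=\rho(y_0)^3+O(a^6\theta)$ and $\sigma^2(\theta+\sigma^2)\lesssim\theta^3+\sigma^3$. This gives \eqref{claim2}.

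Finally suppose that $\sigma>1$ at $y_0$. By \eqref{denominator} and $|f|,|h|<1$, we have $|\gamma|\lesssim\sigma$ and $|P|\lesssim a\sigma$. Also $|\gamma_2|\lesssim\sigma^2$ and $|kP_2|\lesssim a^2$. Hence
$$k^2|\cN|\lesssim k^2\bigl(k^2\sigma^2+a^2+a^2\sigma\bigr)\lesssim ka^3\le a^4 .$$
By \eqref{N4} and \eqref{local2} we have $k^2|\cN_4|\lesssim a^4$ as well. This proves \eqref{claim3}, and with it Lemma \ref{technical}.

\end{document}
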